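\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\B{\mathrm{B}}
\newcommand\D{\mathrm{D}}
\newcommand\Per{\mathrm{P}}
\newcommand\Hm{\mathcal{H}}
\newcommand\1{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\p{\varphi}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\dev{dev}
\DeclareMathOperator\Sing{Sing}

\newtheorem{thm}{Theorem}[section]
\newtheorem{assum}[thm]{Assumption}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Bi-Lipschitz regularity and non-regularity results\\for anisotropic perimeter functionals with critical data}
\author{Claude}
\date{Autonomous unpublished manuscript}
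\maketitle

\begin{abstract}
\noindent We study sets which minimize an anisotropic perimeter plus a datum of critical scaling. Such sets arise as level sets of minimizers of anisotropic total variation functionals. For data in $\mathrm L^N$ we show that, near each flat point, the boundary is straightened by a bi-Lipschitz map of $\R^N$ with constant arbitrarily close to $1$. This proves a conjecture of De Giorgi in all dimensions. For data subject only to an isoperimetric condition, we show that the conclusion fails in every dimension $N\ge3$, however small the constant in that condition. The examples are chord-arc surfaces with small constant which have no bi-Lipschitz parametrization, and so they answer a question of Semmes.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $N\ge2$, and let $\Omega\subseteq\R^N$ be open. We are concerned with the regularity of sets $E$ which locally minimize
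\begin{equation}\label{eq:F}
  \Per_\p(E,\Omega)+\int_{E\cap\Omega}H\dd x\,.
\end{equation}
Here $\Per_\p$ is the perimeter associated with an elliptic, possibly non-even anisotropy $\p$, and the datum $H$ prescribes the anisotropic mean curvature of $\partial E$. By the coarea formula, such sets occur as the superlevel sets of minimizers of
\begin{equation}\label{eq:TV}
  |\D w|_\p(\Omega)+\int_\Omega w\dd\mu\,,\qquad\mu=H\mathcal L^N.
\end{equation}

The classical existence theory for these functionals works with $H\in\mathrm L^N$. Schmidt \cite{Sch25} and Ficola--Schmidt \cite{FS} have extended it to signed measures $\mu$ which satisfy an isoperimetric condition (IC), roughly $|\mu(A)|\le\Per_\p(A)$. This raises the question of what the minimizers look like, and of whether regularity is lost in passing from $\mathrm L^N$ to ICs. Both classes of data are invariant under the scaling of \eqref{eq:F}. They are joined by the Morrey norms
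\begin{equation}\label{eq:morrey}
  \|H\|_{p;U}:=\sup_{x\in\R^N,\,r>0}\Big(r^{p-N}\int_{U\cap\B_r(x)}|H|^p\dd z\Big)^{1/p},\qquad1\le p\le N.
\end{equation}
For $p=N$ this is the $\mathrm L^N$ norm. For $p=1$ it is comparable to the best constant in the IC for $|H|\1_U\mathcal L^N$ on $\R^N$, by a theorem of Meyers--Ziemer \cite{MZ77}.

We recall what is known for the standard perimeter. If $H\in\mathrm L^q$ with $q>N$, then $\partial E$ is of class $\mathrm C^{1,\alpha}$ outside a small singular set. This is due to Massari \cite{Mas75}, and the optimal exponent was found by Schmidt--Sch\"utt \cite{SS25}. For $q=N$, Gonzalez--Massari--Tamanini \cite{GMT93} constructed a minimizer whose boundary spirals around a point, so that it is not a graph there. De Giorgi conjectured that, for $H\in\mathrm L^N$ and outside the singular set, $\partial E$ can nevertheless be parametrized locally by bi-Lipschitz maps; see \cite{Pao98,AP99}. Paolini \cite{Pao98} and Ambrosio--Paolini \cite{AP99} obtained bi-H\"older parametrizations with every exponent below $1$, and \cite{AP99} settles the case $N=2$. To our knowledge, the conjecture has remained open for all $N\ge3$.

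The arguments of \cite{AP99} use only that $E$ is a quasiminimizer with constant close to $1$. They lead to surfaces which are flat at all scales and whose normal has small mean oscillation. These are the chord-arc surfaces with small constant of Semmes \cite{Sem91}, who asked whether all of them have bi-Lipschitz parametrizations. We are not aware of a previous answer. Positive results hold if the flatness is square summable over the scales, by Toro \cite{Tor95} and David--Toro \cite{DT12}. They also hold for two-dimensional surfaces with square integrable curvature or mean curvature, by Toro \cite{Tor94}, M\"uller--\v Sver\'ak \cite{MS95}, and Bi--Zhou \cite{BZ22}. The hypothesis $H\in\mathrm L^N$, however, gives neither a rate for the decay of flatness nor a curvature function on $\partial E$.

Our first main result (Theorem \ref{thm:reg}, Corollary \ref{cor:DG}) proves De Giorgi's conjecture in every dimension. It covers general elliptic anisotropies and all data with small norm \eqref{eq:morrey} for some $p>N-1$. The parametrization is the restriction of an almost isometric map of the whole space.

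Our second main result (Theorem \ref{thm:ex}, Corollary \ref{cor:CASSC}) shows that for $N\ge3$ this regularity is lost at the endpoint $p=1$, even if the IC holds with an arbitrarily small constant. Thus quasiminimality alone cannot yield De Giorgi's conjecture, and the answer to Semmes' question is negative.

We briefly describe the proofs. For the first result, consider the superlevel sets $U_1\supseteq U_2\supseteq\ldots$ of the maximal function $\sup_ss^{-1}\int_{\B_s(z)}|H|^p$. The normal of $\partial E$ can turn by a large angle only along a long chain of nested components of these sets. Each $U_{j+1}$ is so thin within $U_j$ that most spheres miss it. This allows us to undo the rotation of the normal by a deformation which is supported in $U_j$ and is \emph{rigid} on each component of $U_{j+1}$. Each point is then strained only once, however often it is rotated.

For the second result we corrugate a hyperplane on many scales, and on each scale we exempt a net of small holes from all later changes. The holes keep the datum small, while the corrugations make every curve which avoids the holes long. In $\R^{N-1}$, by contrast, the images of the holes can be avoided at almost no cost. This obstruction is due to Bishop \cite{Bis07}. He constructed a planar carpet of zero area all of whose quasiconformal images contain rectifiable curves, and from it an Ahlfors regular surface in $\R^3$ without bi-Lipschitz parametrization. Our contribution is to realize the obstruction with arbitrarily small chord-arc constant, in every dimension, and by a minimizer of \eqref{eq:F}.

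Section \ref{sec:prelim} contains preliminaries, and Section \ref{sec:results} the precise statements. Section \ref{sec:flat} deals with the decay of flatness. The two main results are proved in Sections \ref{sec:reg} and \ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and assumptions}

We write $z=(z',z_N)$ for points of $\R^N$, $\B_r(x)$ for open balls, $\B_r:=\B_r(0)$, and $\omega_m$ for the volume of the unit ball in $\R^m$. A map $f$ is $L$-bi-Lipschitz if $L^{-1}|y-z|\le|f(y)-f(z)|\le L|y-z|$. A set is $s$-separated if its points have mutual distances at least $s$.

For a set $E$ of locally finite perimeter in $\Omega$, we denote by $\nu_E$ the inward normal and by $\partial^*E$ the reduced boundary, and we put $\Per_\p(E,B):=\int_B\p(\,\cdot\,,\nu_E)\dd|\D\1_E|$. The index is dropped for $\p(x,\xi)=|\xi|$. By $\partial E$ we mean the support of $\D\1_E$ in $\Omega$. Thus $\1_E$ is a.e.\ constant on each connected open subset of $\Omega\setminus\partial E$.

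\begin{assum}[elliptic integrands]\label{ass}
The function $\p\colon\R^N\times\R^N\to[0,\infty)$ is positively $1$-homogeneous in $\xi$ and of class $\mathrm C^3$ in $\xi\neq0$. There are $\lambda\ge1$, $\kappa\in(0,1]$, and $[\p]_\kappa\in[0,\infty)$ such that, for $|\xi|=1$, $\zeta\perp\xi$, and $0\le i\le3$,
\[
  \p(x,\xi)\ge\lambda^{-1},\quad|\nabla_\xi^i\p(x,\xi)|\le\lambda,\quad\nabla_\xi^2\p(x,\xi)\zeta\cdot\zeta\ge\lambda^{-1}|\zeta|^2,\quad|\p(x,\xi)-\p(y,\xi)|\le[\p]_\kappa|x-y|^\kappa.
\]
\end{assum}

This assumption is in force from now on.

\begin{defi}[minimizers, flatness]
Let $H\in\mathrm L^1_{\rm loc}(\Omega)$. A set $E$ of locally finite perimeter is a local minimizer in $\Omega$ if
\[
  \Per_\p(E,B)+\int_{E\cap B}H\dd x\le\Per_\p(F,B)+\int_{F\cap B}H\dd x
\]
for all balls $B\Subset\Omega$ and all $F$ with $E\triangle F\Subset B$. The set $E$ is $h$-flat in $\B_r(x)$ in the direction of a unit vector $\nu$ if, for a.e.\ $z\in\B_r(x)$, we have $z\in E$ when $(z-x)\cdot\nu>hr$ and $z\notin E$ when $(z-x)\cdot\nu<-hr$.
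\end{defi}

If $E$ is $h$-flat in $\B_r(x)$ in direction $\nu$, the following hold.
\begin{enumerate}
\item[(F1)] If $y\in\partial E$ and $\B_s(y)\subseteq\B_r(x)$, then $E$ is $(2hr/s)$-flat in $\B_s(y)$ in direction $\nu$.
\item[(F2)] If $E$ is also $h$-flat in $\B_r(x)$ in direction $\nu'$, then $|\nu-\nu'|\le2h$.
\end{enumerate}
The first is clear. The second follows by considering points near the ray from $x$ in direction $\nu-\nu'$.

\subsection{Known estimates for almost minimizers}

By H\"older's inequality, $\|H\|_{1;U}\le C(N)\|H\|_{p;U}$. By \cite[Theorem 4.7]{MZ77} we have the IC
\begin{equation}\label{eq:MZ}
  \int_A|H|\dd x\le C(N)\|H\|_{1;U}\,\Per(A)\qquad\text{for all bounded }A\subseteq U\text{ of finite perimeter.}
\end{equation}

\begin{lem}[density estimates]\label{lem:dens}
Let $B$ be a ball, and suppose that $\Per_\p(E,B)\le\Per_\p(F,B)+\frac1{2\lambda}\Per(E\triangle F)$ whenever $E\triangle F\Subset B$, where $\Per(E,B)<\infty$. Then, for $x\in\partial E$ and $\B_r(x)\subseteq B$,
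\[
  \min\{|\B_r(x)\cap E|,|\B_r(x)\setminus E|\}\ge cr^N,\qquad\Per(E,\B_r(x))\le Cr^{N-1},
\]
with positive constants which depend only on $N$ and $\lambda$.
\end{lem}

\begin{proof}
Let $V(r):=|\B_r(x)\cap E|$. Comparison with $E\setminus\B_r(x)$ gives $\Per(E,\B_r(x))\le(2\lambda^2+1)V'(r)$ for a.e.\ $r$. This yields the perimeter bound. With the isoperimetric inequality it also yields $V^{1-1/N}\le CV'$, and hence $V(r)\ge cr^N$. For the complement one compares with $E\cup\B_r(x)$.
\end{proof}

By \eqref{eq:MZ}, the lemma applies to local minimizers whenever $\|H\|_{1;B}$ is small.

\begin{thm}[regularity of flat almost minimizers]\label{thm:known}
There are $\eps_0,\alpha\in(0,1)$ and $C<\infty$, depending only on $N$ and $\lambda$, with the following property. Let $\p$ be independent of $x$, and let $0<h\le\eps_0$. Suppose that $F$ has finite perimeter in $\B_1$, is $h$-flat in $\B_1$ in direction $e_N$, and satisfies
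\[
  \Per_\p(F,\B_1)\le\Per_\p(G,\B_1)+h|F\triangle G|\qquad\text{whenever }F\triangle G\Subset\B_1.
\]
Then $F$ agrees a.e.\ in $\B_{1/4}$ with $\{z_N>v(z')\}$, where $\|v\|_{\mathrm C^{1,\alpha}(\{|z'|<1/4\})}\le Ch$.
\end{thm}

This is the classical interior regularity theorem; see \cite{Bom82,DS02}, and \cite[Chapter 26]{Mag12} for the isotropic case. These sources assume small excess, which follows from flatness by comparison with a half-space, and they give a uniform $\mathrm C^{1,\alpha}$ bound for $v$. The factor $h$ then comes from Schauder estimates: we have $|v|\le h$, and $v$ solves a linear uniformly elliptic equation in divergence form with H\"older coefficients and right-hand side bounded by $h$.

We also use the classical bounds for the singular set of a local minimizer with $H=0$ and $x$-independent $\p$. This set is empty for $N\le3$ and is $\Hm^{N-3}$-negligible for $N\ge4$, by \cite{SSA77}; compare \cite[Section 1]{DPM15}. In the isotropic case it is empty for $N\le7$ and has Hausdorff dimension at most $N-8$ otherwise \cite[Chapter 28]{Mag12}.

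\section{The main results and their context}\label{sec:results}

We call $E$ \emph{$L$-straight} in a ball $B$ if there is an $L$-bi-Lipschitz bijection $T=(T',T_N)$ of $\R^N$ such that $B\cap\partial E=B\cap\{T_N=0\}$ and $E$ agrees a.e.\ in $B$ with $\{T_N>0\}$.

\begin{thm}[bi-Lipschitz regularity]\label{thm:reg}
Let $N-1<p\le N$ and $\delta>0$. There is $\eps=\eps(N,\lambda,\kappa,p,\delta)>0$ with the following property. Let $E$ be a local minimizer in $\B_R(x_0)$ with $x_0\in\partial E$. If $E$ is $\eps$-flat in $\B_R(x_0)$ and
\[
  \|H\|_{p;\B_R(x_0)}+[\p]_\kappa R^\kappa\le\eps,
\]
then $E$ is $(1+\delta)$-straight in $\B_{R/40}(x_0)$.
\end{thm}

For $p<N$, the norm \eqref{eq:morrey} is controlled by the weak $\mathrm L^N$ norm. So the theorem also covers data which are small in $\mathrm L^{N,\infty}$. For $H\in\mathrm L^N$ the smallness is automatic on small balls, and we obtain:

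\begin{cor}[De Giorgi's conjecture]\label{cor:DG}
Let $E$ be a local minimizer in $\Omega$ with $H\in\mathrm L^N_{\rm loc}(\Omega)$. There is a set $\Sing E\subseteq\partial E\setminus\partial^*E$, closed in $\Omega$, such that for every $x\in\partial E\setminus\Sing E$ and every $\delta>0$ the set $E$ is $(1+\delta)$-straight in a ball centered at $x$.

The set $\Sing E$ is empty for $N\le3$ and is $\Hm^{N-3}$-negligible for $N\ge4$. If $\p(x,\xi)=|\xi|$, it is empty for $N\le7$ and has Hausdorff dimension at most $N-8$ for $N\ge8$.
\end{cor}

In particular, this describes the superlevel sets of the minimizers of \eqref{eq:TV} found in \cite{FS}, when $\p$ is elliptic and $H\in\mathrm L^N$. The spiral of \cite{GMT93} shows that one cannot replace straightness by a representation as a Lipschitz graph. Theorem \ref{thm:reg} and Corollary \ref{cor:DG} are proved in Section \ref{sec:reg}.

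Next we turn to the other end of the scale \eqref{eq:morrey}.

\begin{thm}[failure of bi-Lipschitz regularity under ICs]\label{thm:ex}
Let $N\ge3$, $\p(x,\xi)=|\xi|$, and $\eps>0$. There are a set $E\subseteq\R^N$, which agrees with $\{z_N>0\}$ outside $\B_1$, and a function $H\in\bigcap_{q<N}\mathrm L^q(\R^N)$, supported in $\B_1$, such that:
\begin{enumerate}[{\rm(i)}]
\item $\|H\|_{1;\R^N}\le\eps$, and $\sup_xr^{1-N}\int_{\B_r(x)}|H|\dd z\to0$ as $r\to0$.
\item $E$ is a local minimizer in $\R^N$. Moreover, $\1_E$ minimizes \eqref{eq:TV} on every ball with respect to bounded, compactly supported $\mathrm{BV}$ variations.
\item $\partial E$ is homeomorphic to $\R^{N-1}$, both $\partial E$ and $H$ are smooth away from $0$, and $0\in\partial^*E$.
\item No neighborhood of\/ $0$ in $\partial E$ admits a bi-Lipschitz map into $\R^{N-1}$.
\end{enumerate}
\end{thm}

By \eqref{eq:MZ}, both the positive and the negative part of $\mu=H\mathcal L^N$ satisfy the IC with constant $C(N)\eps$. So the example lies well within the existence theory of \cite{Sch25,FS}. Its boundary is a chord-arc surface with small, and even vanishing, constant:

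\begin{cor}[negative answer to Semmes' question]\label{cor:CASSC}
Let $N\ge3$ and $\delta>0$. If $\eps$ is small enough, the set $E$ of Theorem \ref{thm:ex} has the following property. For all $y\in\partial E$ and $r>0$, it is $\delta$-flat in $\B_r(y)$ in some direction $\nu$, and
\[
  \Big|\frac{\Hm^{N-1}(\B_r(y)\cap\partial E)}{\omega_{N-1}r^{N-1}}-1\Big|+r^{1-N}\int_{\B_r(y)\cap\partial E}|\nu_E-\nu|^2\dd\Hm^{N-1}\le\delta.
\]
As $r\to0$, the same holds with $\delta$ replaced by a quantity which tends to $0$ uniformly in $y$.
\end{cor}

The same bounds hold for the everywhere smooth surfaces of Proposition \ref{prop:smooth}, whose bi-Lipschitz constants are arbitrarily large. Theorem \ref{thm:ex} and Corollary \ref{cor:CASSC} are proved in Section \ref{sec:ex}. We do not know whether Theorem \ref{thm:reg} holds in the intermediate range $1<p\le N-1$.

\section{Decay of flatness}\label{sec:flat}

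The deviation from minimality in $\B_s(y)$ is controlled by
\[
  \dev(y,s):=s^{1-N}\int_{\B_s(y)}|H|\dd x+[\p]_\kappa s^\kappa.
\]
We need a decay estimate which involves $\dev$ at a single center only. Estimates of this kind are familiar. We derive ours from Theorem \ref{thm:known} by a penalization in the spirit of \cite{CL12}.

\begin{lem}[improvement of flatness]\label{lem:step}
There are $\theta,h_*\in(0,\frac1{16})$ and $C<\infty$, depending only on $N$ and $\lambda$, with the following property. Let $E$ be a local minimizer in $\Omega$, let $y\in\partial E$, $\B_r(y)\Subset\Omega$, and $\|H\|_{1;\B_r(y)}\le h_*$. Suppose that $E$ is $h$-flat in $\B_r(y)$ in direction $\nu$, where $0<h\le h_*$.

If $\dev(y,r)\le h^{N+2}$, then $E$ is $\frac h2$-flat in $\B_{\theta r}(y)$ in a direction $\nu'$ with $|\nu'-\nu|\le Ch$.
\end{lem}

\begin{proof}
We may assume $y=0$, $r=1$, $\nu=e_N$. Put $\p_0:=\p(0,\,\cdot\,)$. Let $F$ minimize $\Per_{\p_0}(F,\B_1)+h|F\triangle E|$ among all sets with $F\triangle E\subseteq\overline{\B_{3/4}}$. Then
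\[
  \Per_{\p_0}(F,\B_1)\le\Per_{\p_0}(G,\B_1)+h|F\triangle G|\qquad\text{whenever }F\triangle G\Subset\B_{3/4}.
\]
For small $h_*$, Lemma \ref{lem:dens} applies to $E$ in $\B_1$ and to $F$ in $\B_{3/4}$. In particular, $\Per(F,\B_1)\le\lambda^2\Per(E,\B_1)\le C$. The minimality of $F$ and then that of $E$ give
\[
  \Per_{\p_0}(F,\B_1)+h|F\triangle E|\le\Per_{\p_0}(E,\B_1)\le\Per_{\p_0}(F,\B_1)+C\dev(0,1).
\]
Hence $|F\triangle E|\le Ch^{N+1}$. By the density estimates, each point of $\B_{1/2}\cap\partial F$ lies within distance $\varrho:=Ch^{1+1/N}$ of $\partial E$, and likewise with $E$ and $F$ exchanged.

For small $h_*$ it follows that $F$ is $4h$-flat in $\B_{1/2}$ in direction $e_N$. By Theorem \ref{thm:known}, $\B_{1/8}\cap\partial F$ is a graph with $\mathrm C^{1,\alpha}$ norm at most $Ch$. Choose $z_0\in\partial F$ with $|z_0|\le\varrho$, and put $\nu':=\nu_F(z_0)$. Then $|\nu'-e_N|\le Ch$, and $|(z-z_0)\cdot\nu'|\le Ch|z-z_0|^{1+\alpha}$ for $z\in\B_{1/8}\cap\partial F$. Therefore
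\[
  |z\cdot\nu'|\le Ch(\theta+2\varrho)^{1+\alpha}+2\varrho\le\tfrac12h\theta\qquad\text{for }z\in\B_\theta\cap\partial E,
\]
if we choose first $\theta$ and then $h_*$ small. The two caps $\B_\theta\cap\{\pm z\cdot\nu'>\frac12h\theta\}$ thus miss $\partial E$. They contain the points $\pm\frac\theta2e_N$, near which $\1_E$ equals $1$ and $0$, respectively. This proves the claim.
\end{proof}

\begin{lem}[iteration]\label{lem:iter}
Let $E$, $y$, $r$, $h$, $\nu$ be as in the first paragraph of Lemma \ref{lem:step}.
\begin{enumerate}[{\rm(i)}]
\item If $\dev(y,s)\le h^{N+2}$ for all $s\le r$, then $E$ is $(h/\theta)$-flat in $\B_s(y)$ for all $s\le r$. If in addition $\dev(y,s)\to0$, then $E$ is $o(1)$-flat in $\B_s(y)$ as $s\to0$, at a rate determined by $N$, $\lambda$, $r$, and the rate for $\dev$.
\item Let $\gamma>0$ and $z\in\partial E$ with $0<|z-y|<r$. If $\dev(y,s)\le h^{N+2}(s/r)^\gamma$ for $|z-y|\le s\le r$, then
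\[
  |(z-y)\cdot\nu|\le C(N,\lambda,\gamma)\,h\,|z-y|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) By induction, $E$ is $h$-flat in each $\B_{\theta^kr}(y)$. Let $0<h'<h$. From the scale on at which $\dev\le(h')^{N+2}$, each step halves the flatness until it reaches $h'$, and then preserves it.

(ii) Put $q:=\max\{\frac12,\theta^{\gamma/(N+2)}\}<1$, and let $n$ be the largest integer with $\theta^nr>|z-y|$. For $k\le n$ we have $\dev(y,\theta^kr)\le(q^kh)^{N+2}$. By induction, $E$ is $q^kh$-flat in $\B_{\theta^kr}(y)$ in a direction $\nu_k$, where $\nu_0=\nu$ and $|\nu_{k+1}-\nu_k|\le Cq^kh$. Thus $|\nu_n-\nu|\le Ch/(1-q)$ and $|(z-y)\cdot\nu_n|\le h\theta^nr\le h|z-y|/\theta$.
\end{proof}

\section{Bi-Lipschitz regularity}\label{sec:reg}

\subsection{Superlevel sets of a maximal function}\label{subsec:U}

This subsection and the next do not involve minimizers. We fix $\gamma_0\in(0,1]$ and a compactly supported measure $\tau\ge0$ on $\R^N$ such that
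\begin{equation}\label{eq:tau}
  \tau(\B_s(z))\le s^{1-\gamma_0}\qquad\text{for all }z\in\R^N,\ s>0.
\end{equation}
We put $\Lambda:=4000$, $r_j:=\Lambda^{-j/\gamma_0}$, $U_0:=\R^N$, and for $j\ge1$
\[
  U_j:=\big\{z:\tau(\B_s(z))>\Lambda^{j+1}s\text{ for some }s>0\big\},\qquad d_j:=\dist(\,\cdot\,,\R^N\setminus U_j).
\]
The sets $U_1\supseteq U_2\supseteq\ldots$ are open and bounded. The next lemma rests on the covering argument behind Cartan's lemma.

\begin{lem}[most spheres miss $U_{j+1}$]\label{lem:U}
Let $j\ge1$ and $z\in U_j$.
\begin{enumerate}[{\rm(i)}]
\item The connected component of $U_j$ which contains $z$ lies in $\B_{r_j}(z)$.
\item The set of $t\in(0,d_j(z))$ such that $\partial\B_t(z)$ meets $U_{j+1}$ has measure at most $d_j(z)/100$.
\end{enumerate}
In particular, $d_{j+1}\le\frac12d_j$ on $\R^N$.
\end{lem}

\begin{proof}
Suppose that $\tau(\B_t(z_0))\le\Lambda^it$ for all $t\ge s$, where $i\ge1$. We claim that $U_i\cap\B_s(z_0)$ is covered by balls whose diameters add up to at most $20s/\Lambda$.

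Indeed, each $w\in U_i\cap\B_s(z_0)$ has a radius $t$ with $\tau(\B_t(w))>\Lambda^{i+1}t$. Here $t<s$, since otherwise $\tau(\B_t(w))\le\tau(\B_{2t}(z_0))\le2\Lambda^it$. By Vitali's lemma, the fivefold enlargements of a disjoint family of these balls cover $U_i\cap\B_s(z_0)$. The radii in the family add up to at most $\Lambda^{-i-1}\tau(\B_{2s}(z_0))\le2s/\Lambda$. This proves the claim.

By \eqref{eq:tau}, the claim applies with $i=j$, $z_0=z$, $s=r_j$. So some sphere $\partial\B_t(z)$ with $t<r_j$ misses $U_j$, which gives (i). For (ii), apply the claim with $i=j+1$, $s=2d_j(z)$, and a point $z_0\notin U_j$ nearest to $z$.
\end{proof}

\subsection{Maps with prescribed rotations}

\begin{lem}[collapsing maps]\label{lem:Pi}
For each $j\ge1$ there is a $C(N)$-Lipschitz map $\Pi_j\colon\R^N\to\R^N$ which is locally constant on $U_{j+1}$ and satisfies $|\Pi_j(z)-z|\le d_j(z)$ for all $z$.
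\end{lem}

\begin{proof}
By Vitali's lemma there are points $z_i\in U_j$ such that, with $s_i:=d_j(z_i)$, the balls $\B_{s_i/20}(z_i)$ are disjoint and the balls $\B_{s_i/4}(z_i)$ cover $U_j$. On $\B_{s_i/2}(z_i)$ we have $\frac12s_i\le d_j\le\frac32s_i$. So the latter balls are locally finite in $U_j$ and have overlap at most $C(N)$. By Lemma \ref{lem:U}(ii), the set
\[
  J_i:=\big\{t\in(s_i/4,s_i/2):\partial\B_t(z_i)\cap U_{j+1}=\emptyset\big\}
\]
has measure at least $s_i/8$. Define
\[
  \psi_i(z):=\frac{|J_i\cap(|z-z_i|,\infty)|}{|J_i|}.
\]
This function is $(8/s_i)$-Lipschitz, equals $1$ on $\B_{s_i/4}(z_i)$, and vanishes outside $\B_{s_i/2}(z_i)$. It is constant on every ball contained in $U_{j+1}$, because the values of $|z-z_i|$ on such a ball form an interval disjoint from $J_i$.

Put $\Pi_j:=\sum_i\psi_iz_i/\sum_i\psi_i$ on $U_j$, and $\Pi_j(z):=z$ elsewhere. Then $\Pi_j$ is locally constant on $U_{j+1}$. On $U_j$ we have $\sum_i\psi_i\ge1$, and $|z-z_i|\le d_j(z)$ wherever $\psi_i(z)\neq0$. This gives $|\Pi_j(z)-z|\le d_j(z)$ and $|\nabla\Pi_j|\le C(N)$ on $U_j$. The second bound yields the Lipschitz estimate for segments contained in $U_j$, and the first yields it for all other segments.
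\end{proof}

For $y\neq z$, let $j(y,z)\ge0$ be the largest $j$ such that the segment $[y,z]$ lies in $U_j$. It exists by Lemma \ref{lem:U}(i).

\begin{prop}[prescribed rotations]\label{prop:rot}
For $j\ge0$, let $R_j\colon U_j\to\mathrm{SO}(N)$ be locally constant. Suppose that $R_0$ is the identity matrix and that $\|R_j-R_{j-1}\|\le\eta$ on $U_j$ for $j\ge1$. Then there is a map $\Psi\colon\R^N\to\R^N$ such that
\begin{equation}\label{eq:Psi}
  \big|\Psi(y)-\Psi(z)-R_{j(y,z)}(y)(y-z)\big|\le C(N)\,\eta\,|y-z|\qquad\text{for all }y\neq z.
\end{equation}
\end{prop}

\begin{proof}
For $i\ge1$, put $V_i(z):=(R_i(z)-R_{i-1}(z))(z-\Pi_i(z))$ on $U_i$ and $V_i:=0$ elsewhere. Since $|V_i|\le\eta d_i$ and $d_{i+1}\le\frac12d_i$, we may define
\[
  \Psi(z):=z+\sum_{i\ge1}V_i(z).
\]
Fix $y\neq z$ and write $j:=j(y,z)$. On $[y,z]$, the rotations $R_0,\ldots,R_j$ and the maps $\Pi_1,\ldots,\Pi_{j-1}$ are constant. Hence $V_i(y)-V_i(z)=(R_i-R_{i-1})(y-z)$ for $1\le i<j$. For $i=j\ge1$ the same holds up to an error of size $C(N)\eta|y-z|$. Together with $y-z$, these main terms add up to $R_j(y-z)$.

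The segment contains a point outside $U_{j+1}$, so $d_{j+1}(y)+d_{j+1}(z)\le|y-z|$. Consequently, the remaining terms satisfy $\sum_{i>j}(|V_i(y)|+|V_i(z)|)\le2\eta|y-z|$.
\end{proof}

\subsection{Straightening the boundary}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
We normalize to $x_0=0$ and $R=10$, with flatness in direction $e_N$, and we set $H:=0$ outside $\B_{10}$. Let $\Sigma:=\B_1\cap\partial E$. Constants $C$ depend only on $N,\lambda,\kappa,p$. We will choose first $h\le h_*/3$ small in terms of $\delta$, and then $\eps$ small in terms of $h$.

\emph{Step 1: Flatness at all scales.} For $y\in\Sigma$, the set $E$ is $5\eps$-flat in $\B_4(y)$ by (F1), and $\dev(y,s)\le C\eps$ for $s\le4$. Lemma \ref{lem:iter}(i), applied with $\theta h$ in place of $h$, shows for small $\eps$ that
\begin{equation}\label{eq:allscales}
  E\text{ is $h$-flat in }\B_s(y)\qquad\text{for all }y\in\Sigma,\ s\le4.
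\end{equation}

\emph{Step 2: Choice of the rotations.} The measure $\tau:=\eps^{-p}|H|^p\mathcal L^N$ satisfies \eqref{eq:tau} with $\gamma_0:=p-N+1$. This exponent is positive because $p>N-1$. We use the corresponding sets $U_j$ and radii $r_j$.

For each component $W$ of $U_j$ which meets $\Sigma$, choose $x_W\in W\cap\Sigma$. By \eqref{eq:allscales}, choose a direction $\nu_W$ in which $E$ is $h$-flat in $\B_{4r_j}(x_W)$. Components of different $U_j$ are regarded as distinct, and for $j=0$ we take $x_W=0$ and $\nu_W=e_N$. In all cases,
\begin{equation}\label{eq:W}
  W\cap\Sigma\subseteq\B_{r_j}(x_W),
\end{equation}
by Lemma \ref{lem:U}(i) and $r_0=1$.

If $W'\subseteq W$ is such a component of $U_{j+1}$, then $\B_{4r_{j+1}}(x_{W'})\subseteq\B_{4r_j}(x_W)$. Since $r_j/r_{j+1}$ is a fixed constant, (F1) and (F2) give $|\nu_{W'}-\nu_W|\le Ch$. So there is a rotation $Q$ with $Q\nu_{W'}=\nu_W$ and $\|Q-\mathrm{Id}\|\le Ch$. Starting from $R_0=\mathrm{Id}$, we set $R_{j+1}:=R_jQ$ on $W'$. On components which miss $\Sigma$ we set $R_{j+1}:=R_j$. By induction,
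\begin{equation}\label{eq:Rnu}
  R_j\nu_W=e_N\qquad\text{on each component $W$ of $U_j$ which meets }\Sigma.
\end{equation}
Let $\Psi$ be given by Proposition \ref{prop:rot} with $\eta=Ch$. By \eqref{eq:Psi}, it is $(1+Ch)$-bi-Lipschitz for small $h$. Its image is closed, and is open by invariance of domain. So $\Psi$ is a bijection of $\R^N$.

\emph{Step 3: $\Psi(\Sigma)$ lies in a Lipschitz graph.} Let $y,z\in\Sigma$ be distinct, let $j:=j(y,z)$, and let $W$ be the component of $U_j$ which contains $[y,z]$. By \eqref{eq:W} and (F1), we have $|y-z|<2r_j$, and $E$ is $3h$-flat in $\B_{3r_j}(y)$ in direction $\nu_W$.

Choose $w\in[y,z]\setminus U_{j+1}$. For $|y-z|\le s\le3r_j$ we have $\tau(\B_s(y))\le\tau(\B_{2s}(w))\le2\Lambda^{j+2}s$, that is,
\[
  s^{p-N}\int_{\B_s(y)}|H|^p\dd x\le2\Lambda^2\eps^p(s/r_j)^{\gamma_0}.
\]
With $\gamma:=\min\{\gamma_0/p,\kappa\}$, H\"older's inequality and $r_j\le1$ give $\dev(y,s)\le C\eps(s/(3r_j))^\gamma$ for these $s$. For small $\eps$, Lemma \ref{lem:iter}(ii) then yields $|(y-z)\cdot\nu_W|\le Ch|y-z|$. By \eqref{eq:Psi} and \eqref{eq:Rnu},
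\[
  |\Psi_N(y)-\Psi_N(z)|\le Ch|y-z|.
\]
Since $\Psi$ is $(1+Ch)$-bi-Lipschitz, this implies $|\Psi_N(y)-\Psi_N(z)|\le Ch|\Psi'(y)-\Psi'(z)|$ for small $h$. By Lipschitz extension, $\Psi(\Sigma)$ is contained in the graph of a $Ch$-Lipschitz function $v\colon\R^{N-1}\to\R$.

\emph{Step 4: Conclusion.} Put $T:=(\Psi'-\Psi'(0),\Psi_N-v\circ\Psi')$. This is a $(1+Ch)$-bi-Lipschitz bijection with $T(0)=0$ and $T_N=0$ on $\Sigma$. We require $Ch\le\min\{\delta,1\}$. Then $\B_{1/4}\subseteq T^{-1}(\B_{1/2})\subseteq\B_1$.

The two sets $T^{-1}(\B_{1/2}\cap\{\pm z_N>0\})$ are open, connected, and disjoint from $\partial E$. So $\1_E$ is a.e.\ constant on each of them. They cover $\B_{1/4}$ up to a negligible set, and $0\in\partial E$, so the two constants differ. After changing the sign of $T_N$ if necessary, $E$ agrees a.e.\ in $\B_{1/4}$ with $\{T_N>0\}$. It follows that $\partial E$ agrees there with $\{T_N=0\}$.
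\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DG}]
Call $x\in\partial E$ regular if, for each $h>0$, the set $E$ is $h$-flat in arbitrarily small balls centered at $x$. Let $\Sing E$ consist of the other points of $\partial E$. Both $\|H\|_{N;\B_r(x)}$ and $\dev(x,r)$ tend to $0$ with $r$, locally uniformly in $x$. So Theorem \ref{thm:reg} applies at each regular point, for each $\delta$. Points of $\partial^*E$ are regular by De Giorgi's blow-up theorem and Lemma \ref{lem:dens}. Moreover, Lemma \ref{lem:iter}(i) gives, for $x\in\partial E$ in a compact subset of $\Omega$ and uniformly small $r$,
\begin{equation}\label{eq:crit}
  E\text{ is $h_*$-flat in }\B_r(x)\quad\Longrightarrow\quad x\text{ is regular}.
\end{equation}
By (F1), it follows that $\Sing E$ is closed.

The size bounds follow by Federer's blow-up argument, as in \cite{AP99} for the isotropic case. Suppose that $\Hm^s(\Sing E)>0$ for some $s\ge0$. By \cite[2.10.19]{Fed69}, there are $x\in\Sing E$ and $t_i\to0$ such that $E_i:=(E-x)/t_i$ satisfy $\inf_i\Hm^s_\infty(\overline{\B_1}\cap\Sing E_i)>0$. By the standard compactness argument for almost minimizers, a subsequence converges in $\mathrm L^1_{\rm loc}$ to a local minimizer $E_\infty$ of $\Per_{\p(x,\cdot)}$. By Lemma \ref{lem:dens}, the boundaries converge locally in Hausdorff distance.

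By \eqref{eq:crit}, points of $\Sing E_i$ cannot accumulate at a smooth point of $\partial E_\infty$. So each open neighborhood of $\overline{\B_1}\cap\Sing E_\infty$ contains $\overline{\B_1}\cap\Sing E_i$ for large $i$. Hence $\Hm^s(\Sing E_\infty)>0$. The claims now follow from the bounds recalled at the end of Section \ref{sec:prelim}.
\end{proof}

\section{Failure of bi-Lipschitz regularity under ICs}\label{sec:ex}

In this section $\p(x,\xi)=|\xi|$ and $m:=N-1\ge2$. Constants $c,C>0$ depend only on $N$. The main work lies in the following quantitative statement.

\begin{prop}[smooth examples]\label{prop:smooth}
For all $\eps>0$ and $L\ge1$ there are an open set $E\subseteq\R^N$ with smooth boundary $S$ and a field $\sigma\in\mathrm C^\infty(\R^N,\R^N)$ such that:
\begin{enumerate}[{\rm(a)}]
\item Outside $\B_{7/8}$ we have $E=\{z_N>0\}$ and $\sigma=e_N$, and some diffeomorphism of $S$ onto $\{z_N=0\}$ is the identity there.
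\item $|\sigma|\le1$ on $\R^N$, and $\sigma=\nu_E$ on $S$.
\item $\|\Div\sigma\|_{1;\R^N}\le\eps$.
\item There is no $L$-bi-Lipschitz map from $\B_1\cap S$ into $\R^m$.
\end{enumerate}
\end{prop}

The construction has $K$ stages, each with corrugations of slope $\beta$ and holes of relative radius $a$. At each stage the holes remove a fraction of order $a^m$ of the area which is still being modified. The corrugations increase lengths by a fraction of order $\beta^2$. Detours around the images of the holes cost a length of order $a^{m+1}$. We therefore arrange that $a^{m+1}\ll K^{-1}\ll\beta^2\ll a^m$.

\subsection{Curves which avoid small balls}

The next lemma is our version of Bishop's observation in \cite{Bis07}.

\begin{lem}[cheap detours]\label{lem:curve}
Let $0<b\le\frac1{16}$ and $0<s\le t\le1$, and let $Q\subseteq\R^m$ be $s$-separated. Let $\Gamma$ be a curve in $\R^m$ of length at most $1$ whose endpoints are more than $s$ apart. Then there is a curve $\Gamma'$ with $\dist(\Gamma',Q)\ge bs$ which lies within distance $3t$ of\/ $\Gamma$, whose endpoints lie within $3t$ of those of\/ $\Gamma$, and which satisfies
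\[
  \operatorname{length}\Gamma'\le\operatorname{length}\Gamma+C_1b^{m+1}+C_1s/t,\qquad C_1=C_1(m).
\]
\end{lem}

\begin{proof}
Inscribe in $\Gamma$ a polygon with $n\le2/t$ sides of length at most $t$. Since $Q$ is $s$-separated, there are at most $C(n+1/s)\le C/s$ pairs consisting of a side and a point $q\in Q$ within distance $2s$ of it.

Translate the polygon by a vector $w$ with $|w|<s$. Call a pair a hit if the translated side meets $\B_{bs}(q)$. Only the pairs just counted can be hits. For each of them, a hit requires $w$ to lie within $bs$ of a fixed line, which holds for a fraction at most $Cb^{m-1}$ of all $w$. So we can fix $w$ with at most $Cb^{m-1}/s$ hits.

The balls $\B_{s/2}(q)$ are disjoint. Consider a hit for which neither endpoint of the side lies in $\B_{s/2}(q)$. The side crosses this ball in a chord of half-length at least $s/4$. Move the midpoint of the chord by $2bs$, perpendicularly to the chord and away from $q$. Replace the chord by the resulting two segments. They stay in $\overline{\B_{s/2}(q)}$ and avoid $\B_{bs}(q)$, and the length grows by at most $(2bs)^2/(s/4)=16b^2s$. These changes cost at most $Cb^{m+1}$ in total.

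At most two hits per side remain. So the curve now lies in $\bigcup_q\B_{bs}(q)$ on at most $2n$ maximal parameter intervals. Delete those which contain an endpoint of the curve. Replace each of the others by an arc of length at most $\pi bs$ on the corresponding sphere, which is possible since $m\ge2$. This costs at most $Cs/t$. The distance bounds are clear from the construction.
\end{proof}

\subsection{Construction of the surface}

It suffices to prove Proposition \ref{prop:smooth} for small $\eps$ and with $C\eps$ in place of $\eps$ in (c). The corrugations have the periodic profile
\[
  g(z):=\sum_{i=1}^N3^{-i}\sin z_i,\qquad\text{for which }|g|,|\nabla g|,|\nabla^2g|\le\tfrac12.
\]
This function is not affine on any segment. Otherwise, being analytic and bounded, $t\mapsto g(z+t\xi)$ would be constant for some $z$ and some $\xi\neq0$. But for each nonzero frequency $|\xi_i|$, the term of that frequency with the smallest index has larger amplitude than all others of that frequency together.

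Put $M:=32L^2$. By periodicity and compactness there is $c_M\in(0,1]$ such that
\begin{equation}\label{eq:g}
  \max_J|g-A|\ge c_M\qquad\text{for all affine $A$ and all segments $J$ of length at least }\tfrac1{2M}.
\end{equation}
For $a>0$ we set
\begin{equation}\label{eq:par}
  \beta:=\sqrt{\eps a^m},\qquad K:=\Big\lceil\frac{33M^4}{c_M^2\beta^2}\Big\rceil,\qquad b:=4L^2a.
\end{equation}
Since $Kb^{m+1}\to0$ as $a\to0$, we can fix $a$ such that $b\le\frac1{16}$ and $C_1Kb^{m+1}\le\frac14$. In particular, $a,\beta\le\frac1{64}$. Finally, let
\[
  \vartheta:=\min\Big\{\frac a3,\ \frac1{400L},\ \frac1{8C_1},\ \frac{c_M\beta}{16M}\Big\}.
\]

For $k=0,\ldots,K$ we construct sets $E_k$ with smooth boundaries $S_k$ and fields $\sigma_k$ which satisfy (a) and (b). We also construct functions $\chi_k\in\mathrm C^\infty_{\rm c}(\B_{3/4},[0,1])$ and scales $\ell_k,\rho_k>0$ such that
\begin{equation}\label{eq:rho}
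  \Hm^m(S_k\cap\B_r(x))\le2\omega_mr^m\qquad\text{for }x\in\R^N,\ r\le10\rho_k.
\end{equation}
We abbreviate $I_k(\psi):=\int_{S_k}\psi\chi_k\dd\Hm^m$. To start, let $E_0:=\{z_N>0\}$, $\sigma_0:=e_N$, $\ell_0:=\rho_0:=1$, and choose $\chi_0$ equal to $1$ on $\B_{1/2}$.

Suppose that stage $k-1$ is complete. We perform the following operations with a small parameter $\ell$. The constants in $O(\,\cdot\,)$ may depend on everything fixed so far, but not on $\ell$.

\medskip\noindent\emph{The corrugation.} Let $d$ be the signed distance from $S_{k-1}$, positive in $E_{k-1}$. It is smooth in a tubular neighborhood of uniform width. Put
\[
  v_k(z):=d(z)-\beta\ell\,\chi_{k-1}(z)\,g(z/\ell),\qquad E_k:=\{v_k>0\},\qquad Y:=\{|d|\le2\beta\ell\}.
\]
For small $\ell$, the function $v_k$ is $2$-Lipschitz on $\R^N$. In the tubular neighborhood we have
\begin{equation}\label{eq:v}
  |\nabla v_k-\nabla d|\le\beta\chi_{k-1}+O(\ell),\qquad|\nabla^2v_k|\le\beta\chi_{k-1}/\ell+O(1).
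\end{equation}
Thus $S_k=\{v_k=0\}$ is a normal graph over $S_{k-1}$ of height at most $\beta\ell/2$. It agrees with $S_{k-1}$ where $\chi_{k-1}=0$. The field $n:=\nabla v_k/|\nabla v_k|$ satisfies, on $Y$,
\begin{equation}\label{eq:n}
  1-n\cdot\nabla d=\tfrac12|n-\nabla d|^2\le C\beta^2\chi_{k-1}+O(\ell),\qquad|\Div n|\le C\beta\chi_{k-1}/\ell+O(1).
\end{equation}
For small $\ell$, the nearest-point projection onto $S_{k-1}$ is $2$-Lipschitz on $Y$. It maps $S_k$ diffeomorphically onto $S_{k-1}$ with Jacobian $n\cdot\nabla d+O(\ell)\ge1-C\beta^2$. So \eqref{eq:rho} for $k-1$ gives
\begin{equation}\label{eq:upper}
  \Hm^m(S_k\cap\B_r(x))\le Cr^m,\qquad|Y\cap\B_r(x)|\le C\beta\ell r^m\qquad\text{for }x\in\R^N,\ r\le2\rho_{k-1}.
\end{equation}
For $x\in S_k$, \eqref{eq:v} shows that $\nabla v_k$ stays within $\frac14$ of a fixed unit vector on $\B_\ell(x)$. Hence $S_k$ is a Lipschitz graph there, and
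\begin{equation}\label{eq:lower}
  \Hm^m(S_k\cap\B_r(x))\ge cr^m\qquad\text{for }x\in S_k,\ r\le\ell.
\end{equation}

Let $J$ be a segment of length between $\ell/(2M)$ and $M\ell$ which contains a point where $\chi_{k-1}=1$ and $|d|\le\ell$. On $J$ we have $v_k=A-\beta\ell g(\,\cdot\,/\ell)+O(\ell^2)$ with an affine function $A$. For small $\ell$, \eqref{eq:g} gives
\begin{equation}\label{eq:wiggle}
  \max_J|v_k|\ge\tfrac34c_M\beta\ell\qquad\text{for all such }J.
\end{equation}

\medskip\noindent\emph{The field.} Fix once and for all $\zeta\in\mathrm C^\infty_{\rm c}((-1,1),[0,1])$ with $\zeta(0)=1$. The function $Z:=\zeta(v_k/(\beta\ell))$ is supported in $Y$. Define
\[
  \sigma_k:=Zn+(1-Z)\sigma_{k-1}.
\]
Then (b) holds. So does (a), since $n=e_N$ on $Y\setminus\B_{7/8}$ for small $\ell$. We have
\[
  \Div\sigma_k=(1-Z)\Div\sigma_{k-1}+Z\Div n+\nabla Z\cdot(n-\sigma_{k-1}).
\]
The vector $\nabla Z$ is parallel to $n$, and its length is at most $C/(\beta\ell)$. Moreover, $\sigma_{k-1}=\nabla d+O(\ell)$ on $Y$. So the last term is at most $C(\beta\ell)^{-1}(1-n\cdot\nabla d)+O(1)$ in modulus. By \eqref{eq:n},
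\begin{equation}\label{eq:G}
  |\Div\sigma_k|\le|\Div\sigma_{k-1}|+G_k,\qquad G_k=\big(C\beta\chi_{k-1}/\ell+O(1)\big)\1_{Y\cap\B_1}\le\frac{C\beta}\ell\1_Y,
\end{equation}
where the last inequality holds for small $\ell$. Integration in normal coordinates gives
\begin{equation}\label{eq:Gpsi}
  \int\psi G_k\dd x\le C\beta^2I_{k-1}(\psi)+O(\ell),
\end{equation}
uniformly over all $\rho_{k-1}^{-1}$-Lipschitz functions $\psi\colon\R^N\to[0,1]$.

\medskip\noindent\emph{The holes.} Let $P_k$ be a maximal $\ell$-separated subset of $S_k$. We obtain $\chi_k$ by multiplying $\chi_{k-1}$ with a smooth $[0,1]$-valued function which vanishes on $\bigcup_{x\in P_k}\B_{a\ell}(x)$ and equals $1$ outside $\bigcup_{x\in P_k}\B_{2a\ell}(x)$.

Partition $S_k$ into Borel cells by assigning to each point a nearest point $x\in P_k$. The cell of $x$ contains $S_k\cap\B_{a\ell}(x)$ and lies in $\B_\ell(x)$. By \eqref{eq:upper} and \eqref{eq:lower}, the multiplier vanishes on a fraction at least $c_0a^m$ of each cell, where $c_0=c_0(N)\in(0,1)$. For $\psi$ as above, $\psi\chi_{k-1}$ oscillates by $O(\ell)$ on each cell. Summing over the cells and projecting to $S_{k-1}$, we find
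\begin{equation}\label{eq:decay}
  I_k(\psi)\le\frac{1-c_0a^m}{1-C\beta^2}\,I_{k-1}(\psi)+O(\ell)\le qI_{k-1}(\psi)+O(\ell),\qquad q:=1-\tfrac12c_0a^m.
\end{equation}
The second inequality uses $\beta^2=\eps a^m$, with $\eps$ small in terms of $N$ only.

\medskip\noindent\emph{The scales.} We fix $\ell_k:=\ell$ as a power of $\frac12$ which is small enough for all of the above. We further require that the terms $O(\ell)$ in \eqref{eq:Gpsi} and \eqref{eq:decay} are at most $\beta^2\rho_{k-1}^m/K^2$, and that $\sqrt{\ell_k}\le\vartheta\ell_{k-1}$. Then we choose $\rho_k\le\min\{\rho_{k-1},\beta\ell_k/K\}$ such that \eqref{eq:rho} holds. This is possible because $S_k$ is smooth and is flat outside a compact set. Stage $k$ is now complete.

We set $E:=E_K$, $S:=S_K$, $\sigma:=\sigma_K$, and $\ell_{K+1}:=0$. For $0\le k\le K$ we have
\begin{equation}\label{eq:close}
  \sum_{i>k}\sqrt{\ell_i}\le2\vartheta\ell_k,\qquad\dist(z,S_k)\le\ell_{k+1}\quad\text{for all }z\in S.
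\end{equation}
Also $P_k\subseteq S$, since nothing is changed near $P_k$ after stage $k$. It remains to verify (c) and (d).

\subsection{Smallness of the datum}

\begin{proof}[Proof of Proposition \ref{prop:smooth}\textup{(c)}]
By \eqref{eq:G}, we have $|\Div\sigma|\le\sum_{k=1}^KG_k$. These functions vanish outside $\B_1$, so it suffices to consider balls $\B_r(x)$ with $r\le1$. Put $\psi:=\min\{1,(2-|\,\cdot-x|/r)_+\}$. Let $j$ be the smallest index with $\rho_j\le r$, or $j:=K+1$ if there is none.

For $1\le k<j$ we have $r<\rho_k\le\beta\ell_k/K$. So \eqref{eq:G} gives
\[
  \int_{\B_r(x)}G_k\dd z\le C\beta r^{m+1}/\ell_k\le C\beta^2r^m/K.
\]
If $1\le j\le K$, then $r<\rho_{j-1}$, and \eqref{eq:upper} and \eqref{eq:G} give
\[
  \int_{\B_r(x)}G_j\dd z\le C\beta^2r^m,\qquad I_j(\psi)\le Cr^m.
\]
The second bound is trivial for $j=0$.

For $k>j$ we have $r\ge\rho_{k-1}$. So \eqref{eq:Gpsi} and \eqref{eq:decay} apply to $\psi$, with errors at most $\beta^2r^m/K^2$. Iterating \eqref{eq:decay}, we obtain $I_k(\psi)\le(Cq^{k-j}+1/K)r^m$ for $j\le k\le K$. By \eqref{eq:Gpsi},
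\[
  \sum_{k>j}\int_{\B_r(x)}G_k\dd z\le C\beta^2\Big(\frac1{1-q}+1\Big)r^m.
\]
Altogether, $\int_{\B_r(x)}|\Div\sigma|\dd z\le C\beta^2a^{-m}r^m=C\eps r^m$.
\end{proof}

\subsection{Non-existence of a bi-Lipschitz map}

\begin{proof}[Proof of Proposition \ref{prop:smooth}\textup{(d)}]
Suppose that $f\colon\B_1\cap S\to\R^m$ is $L$-bi-Lipschitz.

\emph{Step 1: There is a short curve on $S$ which avoids all holes.} By (a) and \eqref{eq:close}, the vertical axis meets $S$ at a point $x_*$ with $|x_*|\le\frac14$. We may assume $f(x_*)=0$. Put $D:=1/(16L)$. By invariance of domain, $f(S\cap\B_{1/4}(x_*))$ is open. Its boundary lies in $f(S\cap\partial\B_{1/4}(x_*))$ and thus has distance at least $4D$ from $0$. So this open set contains the ball of radius $4D$ around $0$.

The sets $Q_k:=f(\B_1\cap P_k)$ are $(\ell_k/L)$-separated. Let $\Gamma_0$ be a segment of length $D$ which starts at $0$. For $k=1,\ldots,K$, obtain $\Gamma_k$ from $\Gamma_{k-1}$ by Lemma \ref{lem:curve} with $Q=Q_k$, $s=\ell_k/L$, $t=\sqrt{\ell_k}$, and $b$ from \eqref{eq:par}. The hypotheses of the lemma persist. Indeed, by \eqref{eq:close} all lengths are at most
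\[
  D+C_1Kb^{m+1}+2C_1\vartheta\le1,
\]
and the curve and its endpoints move by at most $6\vartheta\le D/4$ in total.

The curve $\Gamma_k$ has distance at least $bs=4La\ell_k$ from $Q_k$, and $\Gamma_K$ lies within $6\vartheta\ell_k\le2La\ell_k$ of $\Gamma_k$. Hence $\dist(\Gamma_K,Q_k)\ge2La\ell_k$ for all $k$. Parametrize $\Gamma_K$ on $[0,1]$ with constant speed, and put $X:=f^{-1}\circ\Gamma_K$. This curve lies in $\B_{1/2}\cap S$ and has distance at least $2a\ell_k$ from $P_k$ for all $k$. Since $M=2L/D$, we have
\begin{equation}\label{eq:X}
  \chi_k\circ X\equiv1\quad\text{for all }k,\qquad|X'|\le M,\qquad|X(1)-X(0)|\ge1/M.
\end{equation}

\emph{Step 2: There is no such curve.} We use the orthogonality argument which underlies Jones' square function estimate \cite{Jon90}. For $1\le k\le K$, let $X_k$ be the piecewise affine interpolant of $X$ with mesh $\ell_k$, and let $X_{K+1}:=X$. The partitions are nested, so the differences $X_{k+1}'-X_k'$ are orthogonal in $\mathrm L^2$, and
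\begin{equation}\label{eq:orth}
  \sum_{k=1}^K\int_0^1|X_{k+1}'-X_k'|^2\dd t\le M^2.
\end{equation}
Fix $k$. By \eqref{eq:X}, we have $|X_k'|\le M$ and $\int_0^1|X_k'|\dd t\ge1/M$. So the mesh intervals $I$ on which $|X_k'|\ge1/(2M)$ have total length at least $1/(2M^2)$.

For such an interval, \eqref{eq:close} and \eqref{eq:X} show that \eqref{eq:wiggle} applies to the segment $X_k(I)$. Hence
\[
  \max_I|v_k\circ X_k|\ge\tfrac34c_M\beta\ell_k.
\]
On the other hand, $X_{k+1}$ stays within $(M+1)\ell_{k+1}$ of $S_k=\{v_k=0\}$. Since $v_k$ is $2$-Lipschitz,
\[
  |v_k\circ X_{k+1}|\le4M\vartheta\ell_k\le\tfrac14c_M\beta\ell_k.
\]
It follows that $\max_I|X_{k+1}-X_k|\ge\frac14c_M\beta\ell_k$. The two curves agree at the endpoints of $I$, and $|I|=\ell_k$. So the Cauchy--Schwarz inequality gives $\int_I|X_{k+1}'-X_k'|^2\dd t\ge\frac1{16}c_M^2\beta^2|I|$.

Summing over $I$ and $k$ and using \eqref{eq:orth}, we obtain $Kc_M^2\beta^2\le32M^4$. This contradicts \eqref{eq:par}.
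\end{proof}

\subsection{Assembling the example}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
We may assume $\eps\le1$. For $j\ge1$, let $E^j$ and $\sigma^j$ be given by Proposition \ref{prop:smooth} with $2^{-j}\eps$ in place of $\eps$ and with $L=j$. By (a), (b), (c), and the divergence theorem, $\Per(E^j,\B_1)\le\omega_m+1$.

Put $x_j:=2^{-j}e_1$ and choose $0<t_j\le4^{-j-1}$. The balls $\B_{t_j}(x_j)$ are disjoint. In each of them let $E:=x_j+t_jE^j$ and $\sigma:=\sigma^j((\,\cdot-x_j)/t_j)$. Elsewhere let $E:=\{z_N>0\}$ and $\sigma:=e_N$. Define $H:=\Div\sigma$ on $\R^N\setminus\{0\}$, and write $H=\sum_jH_j$ with $H_j$ supported in $\B_{t_j}(x_j)$.

For $q<N$, the norm $\|H_j\|_{\mathrm L^q}$ is proportional to $t_j^{N/q-1}$. We take $t_j$ so small that this norm is at most $2^{-j}$ for $q=N-1/j$. Then $H\in\mathrm L^q$ for all $q<N$. By scaling, $\|H_j\|_{1;\R^N}\le2^{-j}\eps$, and each $H_j$ is bounded. This gives (i).

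The modified balls contribute $o(r^m)$ to the perimeter in $\B_r$ as $r\to0$. So $E$ has locally finite perimeter and $0\in\partial^*E$. The diffeomorphisms in (a) combine to a homeomorphism of $\partial E$ onto $\{z_N=0\}$. This gives (iii).

For (ii), let $B$ be a ball, and let $w\in\mathrm{BV}(B)$ be bounded with $w-\1_E$ compactly supported in $B$. By (b),
\[
  |\D w|(B)-|\D\1_E|(B)\ge\int_B\sigma\cdot\mathrm d\D(w-\1_E)=-\int_B(w-\1_E)H\dd x.
\]
To justify the integration by parts, multiply the bounded field $\sigma$ by cut-off functions which vanish near $0$ and whose gradients tend to $0$ in $\mathrm L^1$.

Finally, each neighborhood of $0$ in $\partial E$ contains a scaled copy of $\B_1\cap\partial E^j$ for all large $j$. So (iv) follows from (d).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:CASSC}]
For all $y\in\partial E$ and $R>0$, the set $E$ is $(2/R)$-flat in $\B_R(y)$, and $\dev(y,R)\le\eps$. Given $h>0$, we apply Lemma \ref{lem:iter}(i) from a large radius downwards. For small $\eps$, it shows that $E$ is $h$-flat in all balls centered on $\partial E$. By Theorem \ref{thm:ex}(i), it also shows that the flatness tends to $0$ with the radius, uniformly in the center.

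Let $E$ be $h$-flat in $\B_r(y)$ in direction $\nu$. For a.e.\ $t\in(r/2,r)$, the traces of $E$ and of the half-space $\{(z-y)\cdot\nu>0\}$ on $\partial\B_t(y)$ differ on a set of area at most $Chr^m$. We replace $E$ by this half-space in $\B_t(y)$ and let $t\to r$. Minimality and the divergence theorem give, respectively,
\[
  \Per(E,\B_r(y))\le\big(\omega_m+Ch+\dev(y,r)\big)r^m,\qquad\int_{\B_r(y)\cap\partial E}\nu_E\cdot\nu\dd\Hm^m\ge(\omega_m-Ch)r^m.
\]
Since $|\nu_E-\nu|^2=2(1-\nu_E\cdot\nu)$, the quantity in the corollary is at most $C(h+\dev(y,r))$. Both assertions follow.
\end{proof}

\end{document}
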